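\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\vphi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\te}{\widetilde{e}}
\newcommand{\tf}{\widetilde{f}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
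\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title{Crystals, Fusion Rings and Hecke Algebras of Kleinian Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A concrete model of a crystal, such as those collected in \cite{K1}, turns
multiplicities in a tensor product into a counting problem.
The Satake isomorphism does something similar: tensor product multiplicities
are the leading terms of the structure constants of a Hecke algebra.
This paper gives a theorem of Satake type for the \emph{fusion ring} of a
simply-laced affine Lie algebra $\g$, at an arbitrary level $k$.
Its proof goes through a realization of crystals.

The closest earlier constructions are:
\begin{enumerate}
\item integrable $\g$-modules of level $k$ and their crystals, obtained from
quiver varieties, that is, from sheaves of rank $k$ on a Kleinian singularity
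(\cite{Lu,Na,KS,Sa});
\item the fusion ring of type $A$ and a deformation of it, obtained from the
commuting Hamiltonians of a periodic chain of bosons (\cite{KoS,Ko});
\item Hecke operators defined by integration over a local field, for bundles
on a curve (\cite{BK,EFK}).
\end{enumerate}
We apply the idea of (3) to the surfaces in (1), and obtain an analogue of (2)
in all the types $A$, $D$, $E$.
A different geometric approach to fusion rings, by braid varieties, is
found in \cite{Mi}.

Let $F$ be a field with $q$ elements, and let $\Gamma\subset SL_2(F)$ be a
subgroup whose order is greater than $2$ and prime to $q$.
Assume that $F$ is a splitting field of $\Gamma$.
The McKay graph of $\Gamma$ is the Dynkin diagram of an affine Lie algebra $\g$
of type $A_n^{(1)}$ ($n\ge2$), $D_n^{(1)}$ or $E_n^{(1)}$.
The $\Gamma$-equivariant vector bundles of rank $k$ on $\Spec F[[x,y]]$ are
classified by the set $P_k$ of dominant weights of level $k$.
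Modifying these bundles along an invariant curve through the origin, we shall
define in \S3 a Hecke operator on $\bigoplus_{\La\in P_k}\R\,[\La]$.
Let $\cH_k(F)$ be the algebra generated by these operators, for all reduced
invariant curves and modifications of all ranks.

\begin{theorem}\label{th:main}
Let $k\ge1$.
\begin{enumerate}
\item[(i)] $\cH_k(F)$ is commutative and semisimple, and it has a unique basis
$\{T_\la\}_{\la\in P_k}$ with $T_\la[k\La_0]=[\la]$.
\item[(ii)] Write $T_\la T_\mu=\sum_\nu N_{\la\mu}^\nu(F)\,T_\nu$, and let
$F_n$ be the extension of $F$ of degree $n$.
Then
$$\lim_{n\to\infty}N_{\la\mu}^\nu(F_n)=N_{\la\mu}^\nu,$$
where $N_{\la\mu}^\nu$ is the fusion coefficient of $\g$ at level $k$.
\end{enumerate}
\end{theorem}

The entries of the generators of $\cH_k(F)$ are weighted counts of equivariant
fractional ideals of a plane curve.
Their leading terms count irreducible components, and the tool for (ii) is the
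identification of these components with the crystal of a fundamental
representation of level zero (\S4).

The theorem has two limitations.
We do not prove that $N_{\la\mu}^\nu(F)$ is a rational function of $q$.
Nor do we obtain a positive rule for $N_{\la\mu}^\nu$ with three arbitrary
weights: the Hecke operators have non-negative entries, but a general $T_\la$
is only known as a signed combination of their products.

\section{Preliminary}

\subsection{Crystals and the fusion ring}
Let $I\ni0$ be the index set of $\g$, and $I_0=I\setminus\{0\}$.
All weights, including the simple roots $\alpha_i$, are taken in
$\bigoplus_{i\in I}\Z\La_i$, and we write $\mu(i)=\langle h_i,\mu\rangle$.
The weights of level zero form the weight lattice of the finite-dimensional
algebra $\g_0$.
It has fundamental weights $\varpi_r$ ($r\in I_0$), the dominance order $\le$,
and an inner product with $(\alpha_i,\mu)=\mu(i)$ for all $i\in I$.
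Let $W_0\subset W$ be the finite and affine Weyl groups, and
$\rho=\sum_{i\in I}\La_i$.
For crystals we follow the terminology of \cite{K1}.

Let $B_r$ be the crystal of the level-zero fundamental representation
$W(\varpi_r)$ of the quantum affine algebra, and $\chi_r$ its character.
By \cite[\S5]{K2}, $B_r$ is finite, normal and connected, its weights lie in
the convex hull of $W_0\varpi_r$, and each weight in $W_0\varpi_r$ occurs once.
By \cite{NS}, it is the crystal of Lakshmibai--Seshadri paths of shape
$\varpi_r$, taken modulo the null root.

The \emph{string} of an element $b$ along a word $(i_1,\dots,i_l)$ is the
sequence of exponents $(a_1,\dots,a_l)$ in
$\tf_{i_l}^{\max}\cdots\tf_{i_1}^{\max}b$.
In a normal crystal the following \emph{exchange rule} holds (\cite[\S2]{Li2}).
If $i,j$ are not adjacent, the strings along $(i,j)$ and $(j,i)$ are reverses
of each other.
If they are adjacent and $(a_1,a_2,a_3)$ is the string along $(i,j,i)$, then
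the string along $(j,i,j)$ is
\begin{equation}\label{eq:exchange}
\bigl(\max(a_3,a_2-a_1),\ a_1+a_3,\ \min(a_1,a_2-a_3)\bigr).
\end{equation}

The fusion ring $\bigoplus_{\La\in P_k}\Z[\La]$ is a quotient of the character
ring of $\g_0$, with unit $[k\La_0]$.
By the Kac--Walton formula (\cite[Exercise 13.35]{Kac}, \cite{Wa}), for a
character $\chi=\sum m(\mu)e^\mu$ the coefficient of $[\La]$ in
$\chi\cdot[\La']$ is
\begin{equation}\label{eq:KW}
\sum_{w\in W}(-1)^{\ell(w)}m\bigl(w(\La+\rho)-\La'-\rho\bigr).
\end{equation}

\begin{lemma}\label{lem:KW}
The coefficient of $[\La]$ in $\chi_r\cdot[\La']$ is the number of $b\in B_r$
such that $\wt(b)=\La-\La'$ and $\vphi_i(b)\le\La(i)$ for all $i\in I$.
\end{lemma}

\begin{proof}
We use Littelmann's involution (\cite[\S9]{Li1}).
The sum \eqref{eq:KW} runs over pairs $(w,b)$, where $b$ is a path.
Suppose that $\La'+\rho+b$ meets a wall $h_i=0$.
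Take the first such time, and the smallest such $i$ at that time.
Let $n$ be the value of $h_i$ at the end point; it is not zero.
Replace $(w,b)$ by $(s_iw,\tf_i^{\,n}b)$ if $n>0$, and by
$(s_iw,\te_i^{\,-n}b)$ if $n<0$.
The path is unchanged up to the chosen time, so this is a sign-reversing
involution.
The remaining pairs have $w=1$.
Since the minimum of $h_i$ on $b$ is the integer $-\eps_i(b)$, they are those
with $\eps_i(b)\le\La'(i)$, or equivalently $\vphi_i(b)\le\La(i)$, for all $i$.
\end{proof}

\subsection{Lattices}
Set $O=F[[x,y]]$.
A \emph{module} is a $\Gamma$-equivariant $O$-module, and $\Hom$ and $\Ext$ are
equivariant.
Let $S_i$ ($i\in I$) be the irreducible representations of $\Gamma$, with $S_0$
trivial.
They are also the simple modules.
For a dominant weight $\La$, set
$\cP_\La=\bigoplus_i(O\otimes S_i)^{\oplus\La(i)}$.
Its rank is the level of $\La$.

If $M$ and $N$ are finitely generated and their supports meet at most at the
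origin, local duality gives
\begin{equation}\label{eq:CY}
\Ext^n(M,N)\simeq\Ext^{2-n}(N,M)^*.
\end{equation}
Let $\langle M,N\rangle=\sum(-1)^n\dim\Ext^n(M,N)$ in this case.
The Koszul complex shows that $\langle S_i,S_j\rangle$ is the Cartan matrix,
and that $\Ext^1(S_i,S_i)=0$.

Let $C$ be a reduced $\Gamma$-invariant curve in $\Spec O$.
A \emph{type} supported on $C$ is a finitely generated equivariant module $V$
over the total ring of fractions of $C$.
Since $\Gamma$ acts freely outside the origin, $V$ amounts to a family of
vector spaces $K_a^{s_a}$, where the $K_a$ are the local fields of the branches
of $C/\Gamma$.
Thus $\Aut V=\prod_aGL_{s_a}(K_a)$.

A \emph{lattice} in $V$ is a finitely generated submodule $L$ which spans $V$
over the ring of fractions.
It has depth one, so its minimal resolution has the form
\begin{equation}\label{eq:res}
0\to\cP_{\eps(L)}\to\cP_{\vphi(L)}\to L\to0 .
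\end{equation}
An invariant element of $(x,y)$ acts invertibly on $V$, so $\Ext^*(S_i,V)=0$.
Hence the coefficients of the weights $\vphi(L)$ and $\eps(L)$ are
\begin{align*}
\vphi_i(L)&=\dim\Hom(L,S_i),\\
\eps_i(L)&=\d\dim\Ext^1(L,S_i)=\dim\Hom(S_i,V/L).
\end{align*}
Set $\wt(L)=\vphi(L)-\eps(L)$.
This is a weight of level zero, and $\wt(L)(i)=\langle L,S_i\rangle$.
If $L/L'\simeq S_i$, then $\wt(L')=\wt(L)-\alpha_i$.
The kernel of any surjection $\cP_\La\to L$ is isomorphic to
$\cP_{\La-\wt(L)}$.

\subsection{The minimal resolution}\label{ss:res}
The facts recalled here hold after extending $F$ to an algebraically closed
field.
Let $\pi\colon Y\to\Spec O^\Gamma$ be the minimal resolution, and let $\cM_i$
be the quotient of $\pi^*(O\otimes S_i)^\Gamma$ by its torsion.
Note that $\cM_0=\cO_Y$.
Set $\cM=\bigoplus_{i\in I}\cM_i$.
\begin{enumerate}
\item[(a)] (\cite{AV}) The $\cM_i$ are vector bundles.
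The exceptional curves can be labelled $E_j$ ($j\in I_0$) so that
$c_1(\cM_i)\cdot E_j=\delta_{ij}$ and $E_i\cdot E_j=-(\alpha_i,\alpha_j)$.
\item[(b)] (\cite[Theorem 12.1]{Lip}) A line bundle of non-negative degree on
each $E_j$ is generated by its sections.
\item[(c)] (\cite{KV}, \cite[\S3]{VdB}, \cite{RV})
$\Pi:=\End(\cM)=\End(\cP_\rho)$ is the completed preprojective algebra of $\g$.
We identify modules with right $\Pi$-modules by $\Hom(\cP_\rho,-)$.
The functor $\mathrm{RHom}(\cM,-)$ is an equivalence of bounded derived
categories.
It sends $\cM$ to $\Pi$, $\cO_{E_j}(-1)[1]$ to $S_j$, and the structure sheaf
of a closed point to a module whose dimension vector is the null root $\delta$.
\item[(d)] (\cite[\S6]{IR}, \cite[\S III.1]{BIRS})
Let $J_i\subset\Pi$ be the annihilator of $S_i$.
For a reduced expression $w=s_{i_1}\cdots s_{i_l}$, the ideal
$J_w=J_{i_1}\cdots J_{i_l}$ depends only on $w$, and
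$-\otimes^{\mathrm L}_\Pi J_w$ acts on dimension vectors by $w^{-1}$.
Every two-sided ideal $J$ of finite codimension with $\Ext^1_\Pi(J,J)=0$ is one
of the $J_w$.
\end{enumerate}
For a lattice $L$, the sublattice $LJ_i$ is the kernel of
$L\to S_i^{\oplus\vphi_i(L)}$, and $\vphi_i(LJ_i)=0$.

\section{Hecke operators}

Let $V$ be a type and $\La\in P_k$.
Let $\Hom^\circ(\cP_\La,V)$ be the open set of maps $\xi\colon\cP_\La\to V$
whose image is a lattice.
This image is a locally constant function of $\xi$, by Nakayama's lemma.
For a Haar measure $d\xi$ on $\Hom(\cP_\La,V)$, the measure
\begin{equation}\label{eq:measure}
\frac{d\xi}{\vol\Hom(\cP_\La,\xi(\cP_\La))}
\end{equation}
on $\Hom^\circ(\cP_\La,V)$ is independent of $d\xi$ and invariant under
$\Aut V$.
The unimodular group $\Aut V$ acts freely, and the quotient is a product of
Grassmannians over the $K_a$, hence compact.
It parametrizes the modifications $\ker\xi\subset\cP_\La$ of type $V$.

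Fix a Haar measure on $\Aut V$.
Let $m_V(\La,\La')$ be the volume, for the quotient measure, of the set of
modifications isomorphic to $\cP_{\La'}$.
We define the \emph{Hecke operator}
$$H_V[\La']=\sum_{\La\in P_k}q^{|\La-\La'|^2/2}\,m_V(\La,\La')\,[\La].$$
The algebra $\cH_k(F)$ is generated by all the $H_V$.
It does not depend on the Haar measures.

Any two of our curves meet at the origin, so it is not evident that their
operators commute.
The Gaussian factor is what makes them commute.

\begin{Prop}\label{prop:comm}
If the supports of $V_1$ and $V_2$ have no common component, then
$H_{V_1}H_{V_2}=H_{V_2}H_{V_1}$, and this product is a positive multiple of
$H_{V_1\oplus V_2}$.
\end{Prop}

\begin{proof}
Let $L_1\subset V_1$ and $L_2\subset V_2$ be lattices, of weights $\mu_1$ and
$\mu_2$.
We have $\Hom(L_1,L_2)=\Ext^2(L_1,L_2)=0$.
Consider the number
$$c=\dim\Ext^1(L_1,L_2)+(\mu_1,\mu_2)=(\mu_1,\mu_2)-\langle L_1,L_2\rangle .$$
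If $L_2$ is replaced by a sublattice with quotient $S_i$, both terms on the
right decrease by $\mu_1(i)$.
By \eqref{eq:CY}, $c$ is symmetric in $L_1$ and $L_2$.
Any two lattices in the same type are joined by such steps and their inverses.
Hence $c$ depends only on the unordered pair $\{V_1,V_2\}$.

Set $\cP=\cP_\La$, and take $\xi=(\xi_1,\xi_2)\in\Hom(\cP,V_1\oplus V_2)$ with
$\xi_1\in\Hom^\circ(\cP,V_1)$.
Put $L_1=\xi_1(\cP)$ and $\cP'=\ker\xi_1$.
Since $\cP$ and $\cP'$ agree at the generic points of the support of $V_2$, the
restriction $\xi_2\mapsto\eta:=\xi_2|_{\cP'}$ identifies $\Hom(\cP,V_2)$ with
$\Hom(\cP',V_2)$.
We have $\ker\xi=\ker\eta$.
With $L=\xi(\cP)$ and $L_2=\eta(\cP')=L\cap V_2$, there is an exact sequence
$$0\to L_2\to L\to L_1\to0.$$
So $L$ is a lattice if and only if $L_2$ is one.
In that case
\begin{align*}
\vol\Hom(\cP,L)&=\vol\Hom(\cP,L_1)\cdot\vol\Hom(\cP,L_2),\\
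\vol\Hom(\cP',L_2)&=\vol\Hom(\cP,L_2)\cdot\#\Ext^1(L_1,L_2).
\end{align*}
Therefore the measure \eqref{eq:measure} for $\xi$ is
$q^{c-(\mu_1,\mu_2)}$ times the product of the measures \eqref{eq:measure} for
$\xi_1$ and for $\eta$.
Moreover
$$q^{|\mu_1+\mu_2|^2/2}\,q^{c-(\mu_1,\mu_2)}
=q^c\,q^{|\mu_1|^2/2}\,q^{|\mu_2|^2/2}.$$
Give $\Aut V_1\times\Aut V_2$ the product measure, and integrate over $\eta$
and then over $\xi_1$.
We obtain $H_{V_1\oplus V_2}=q^cH_{V_1}H_{V_2}$.
The same argument gives $H_{V_1\oplus V_2}=q^cH_{V_2}H_{V_1}$.
\end{proof}

Fix $r\in I_0$.
Let $D\simeq\Spec F[[u]]$ be a curve in $Y$ which meets $E_r$ transversally at
a rational point and meets no other $E_j$.
There are infinitely many such $D$, because $E_r$ is a projective line over $F$
with at least four rational points, and it meets at most three other
exceptional curves.
The part of $D$ outside $E_r$ pulls back to the generic points of an invariant
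reduced curve in $\Spec O$.
Let $V_D$ be its ring of fractions, regarded as a type.
Then $\Aut V_D=F((u))^\times$, and we give $F[[u]]^\times$ the volume one.
Set
$$H_r=q^{-|\varpi_r|^2/2}H_{V_D}.$$
We also use the notation
$$t=q^{-1},\qquad d(\mu)=\tfrac12\bigl(|\varpi_r|^2-|\mu|^2\bigr),\qquad
(t)_\La=\prod_{i\in I}\prod_{a=1}^{\La(i)}(1-t^a),$$
with $1/(t)_\La=0$ if $\La$ is not dominant.

For the measure \eqref{eq:measure}, the volume of the set of maps with image
$L$ is the probability that a map $\cP_\La\to L$ is surjective.
By Nakayama's lemma it is $(t)_\La/(t)_{\La-\vphi(L)}$.
Hence the coefficient of $[\La]$ in $H_r[\La']$ is
\begin{equation}\label{eq:Hr}
H_r(\La,\La')=t^{d(\La-\La')}\sum_L\frac{(t)_\La}{(t)_{\La-\vphi(L)}},
\end{equation}
where $L$ ranges over the lattices of weight $\La-\La'$ in $V_D$, modulo
$u^\Z$.

\begin{example}
Let $\Gamma$ be a cyclic group of diagonal matrices, and take the curve $y=0$.
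The lattices are the $x^aF[[x]]$.
With a suitable cyclic numbering of $I$, \eqref{eq:Hr} reads
$$H_1[\La]=\sum_{i\in I}(1-t^{\La(i)+1})\,[\La+\La_i-\La_{i-1}],$$
where non-dominant weights are omitted.
This is the hopping operator of the periodic $q$-boson chain studied in
\cite{Ko}.
\end{example}

\section{Realization by fractional ideals}

In this section we extend the scalars to an uncountable algebraically closed
field, and all lattices lie in $V=V_D$.
We say that a lattice is \emph{extremal} if its weight belongs to
$W_0\varpi_r$.

Let $\widetilde O\subset V$ be the ring of the normalized curve, and
$\mathfrak c$ the conductor.
The group $\Gamma$ permutes the branches transitively.
So $\widetilde OL$ is a power of the radical of $\widetilde O$, and
$\mathfrak c\widetilde OL\subset L\subset\widetilde OL$.
It follows that the lattices with a given dimension vector relative to a fixed
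lattice all lie between two fixed lattices.
They form a closed subvariety of a Grassmannian, defined over $F$.

The weight determines the relative dimension vector modulo $\delta$.
Multiplication by $u$ lowers this vector by exactly $\delta$, as one sees on
the lattice $\Hom(\cM,\cO_D)$.
Thus the lattices of weight $\mu$, modulo $u^\Z$, form a projective variety
$X_\mu$.
The sum in \eqref{eq:Hr} runs over $X_{\La-\La'}(F)$.

\begin{theorem}\label{th:crystal}
Each $X_\mu$ is empty or of pure dimension $d(\mu)$, and its irreducible
components are defined over $F$.
There is a bijection $b\mapsto X(b)$ from $B_r$ to the set of irreducible
components of all the $X_\mu$ such that a general $L\in X(b)$ satisfies
$\wt(L)=\wt(b)$ and $\vphi_i(L)=\vphi_i(b)$ for all $i\in I$.
\end{theorem}

We use the Grassmann bundles of \cite{Lu,KS}.
Let $X_\mu^{i,c}\subset X_\mu$ be the locally closed subset on which
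$\vphi_i=c$; it is open when $c=0$.
For $L_0\in X^{i,0}_{\mu-c\alpha_i}$, the space $\Hom(S_i,V/L_0)$ has dimension
$2c-\mu(i)$.
Its subspaces of dimension $c$ correspond to the $L\in X_\mu^{i,c}$ with
$LJ_i=L_0$.
So, if $X_\mu^{i,c}$ is not empty,
\begin{equation}\label{eq:bundle}
X_\mu^{i,c}\to X^{i,0}_{\mu-c\alpha_i},\qquad L\mapsto LJ_i
\end{equation}
is a Grassmann bundle.
Its relative dimension is $c(c-\mu(i))=d(\mu)-d(\mu-c\alpha_i)$.

In \cite{Lu,KS} one argues by induction on the dimension of a module.
Here the descent $L\mapsto LJ_i$ never stops.
The next three lemmas show that it reaches an extremal lattice instead.

\begin{lemma}\label{lem:ext}
The weight of any lattice lies in the convex hull of $W_0\varpi_r$.
If $\mu\in W_0\varpi_r$, then $X_\mu$ is a single point, at which
$\vphi_i=\max(0,\mu(i))$.
\end{lemma}

\begin{proof}
The equivalence (c) takes \eqref{eq:res} to an exact sequence
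\begin{equation}\label{eq:sheaf}
0\to\cM^1\to\cM^0\to\cF_L\to0,\qquad\cF_L=L\otimes_\Pi\cM,
\end{equation}
where $\cM^0$ and $\cM^1$ are sums of the $\cM_i$.
The determinant of the first map has divisor $D+\sum_jz_jE_j$, where $z_j\ge0$
is the length of $\cF_L$ at the generic point of $E_j$.
Intersecting with the exceptional curves and using (a), we get
\begin{equation}\label{eq:weight}
\wt(L)=\varpi_r-\sum_{j\in I_0}z_j\alpha_j .
\end{equation}
All the $z_j$ vanish if and only if $\cF_L$ is a line bundle on $D$, that is,
$L\in u^\Z\Hom(\cM,\cO_D)$.
Hence $X_{\varpi_r}$ is a point.

A lattice of weight $\mu$ has $\vphi_i\ge\mu(i)$ and $\eps_i\ge-\mu(i)$.
So it contains, or is contained in, a lattice of weight $s_i\mu$.
Together with \eqref{eq:weight}, this proves the first assertion.

Let $\mu\in W_0\varpi_r$.
Then $\mu+\alpha_i$ and $\mu-\alpha_i$ cannot both be weights of lattices.
Thus $\vphi_i\eps_i=0$ on $X_\mu$, which gives the formula for $\vphi_i$.
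Now \eqref{eq:bundle} gives a bijection between $X_\mu$ and $X_{s_i\mu}$.
\end{proof}

We call $w\in W$ \emph{absorbing} if $LJ_w$ is extremal for every lattice $L$.
By Lemma \ref{lem:ext}, if $L$ is extremal then so is $LJ_i$.
Hence a product $w_1ww_2$ in which the lengths add is absorbing whenever $w$
is.

\begin{lemma}\label{lem:abs}
Let $j\in I_0$, and let $\beta=\sum_{i\in I_0}\beta_i\alpha_i$ be a positive
multiple of $\sum_{i\in I_0\setminus\{j\}}\varpi_i$ in the root lattice.
For $m\gg0$, the translation by $\epsilon m\beta$ is absorbing.
Here $\epsilon$ is a sign independent of $j$, $\beta$ and $m$.
\end{lemma}

\begin{proof}
The divisor $Z=m\sum\beta_iE_i$ is effective, and $-Z\cdot E_i=m\beta(i)\ge0$.
By (b), $\cM(-Z)$ is a quotient of a sum of copies of $\cM$.
Since $H^2$ vanishes on $Y$, we obtain $\Ext^{>0}(\cM,\cM(-Z))=0$.
Under (c), the bundle $\cM(-Z)$ therefore corresponds to
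$$J=\Hom(\cM,\cM(-Z))\subset\Pi .$$
This is a two-sided ideal of finite codimension, and
$\Ext^1_\Pi(J,J)=\Ext^1(\cM,\cM)=0$.
By (d), $J=J_w$ for some $w$.

The functor $-\otimes_\Pi^{\mathrm L}J$ corresponds to the twist by
$\cO_Y(-Z)$.
This twist fixes the class of a point, and it adds $m\beta(i)$ times that class
to the class of $\cO_{E_i}(-1)$.
By (c), it acts on dimension vectors by
$\alpha\mapsto\alpha-m(\beta,\alpha)\delta$.
Hence $w$ is the translation by $\epsilon m\beta$, for a fixed sign $\epsilon$.

Fix a lattice $L$.
From \eqref{eq:res}, \eqref{eq:sheaf} and the vanishing above, we get
$$L\otimes_\Pi J=\Hom(\cM,\cF_L(-Z)),\qquad
(L\otimes_\Pi J)\otimes_\Pi\cM=\cF_L(-Z).$$
So the surjection $L\otimes_\Pi J\to LJ$ induces a surjection
$p\colon\cF_L(-Z)\to\cF_{LJ}$.
Let $\cT\subset\cF_L$ be the largest subsheaf supported on the exceptional
divisor.
Since $\cM_0=\cO_Y$, a section of $\cT(-Z)$ is an element of $L\otimes_\Pi J$.
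It generates a submodule of finite length, so its image in $LJ\subset V$ is
zero.
Hence $p$ kills all sections of $\cT(-Z)$.

By (b), $\cO_Y(-\sum\beta_iE_i)$ is the pull-back of an ample line bundle on
the surface obtained by contracting $E_j$.
For $m\gg0$, the sections of $\cT(-Z)$ therefore generate it outside $E_j$.
Then $\cF_{LJ}$ vanishes at the generic point of $E_i$ for each $i\ne j$.
By \eqref{eq:weight}, $\wt(LJ)=\varpi_r-z\alpha_j$ for an integer $z$.
Since $|\wt(LJ)|\le|\varpi_r|$, we have $z=0$ or $z=\delta_{rj}$.
In both cases $LJ$ is extremal.

It remains to choose $m$ independently of $L$.
The set of $L$ for which $LJ$ is extremal is constructible, by
\eqref{eq:bundle}.
It increases with $m$, since the lengths of these translations add.
The union of these sets over $m$ is the variety $\bigsqcup_\mu X_\mu$, which is
of finite type.
As the base field is uncountable, one of them is already the whole variety.
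\end{proof}

Let $A$ be the fundamental alcove, and identify $w\in W$ with the alcove $wA$.
Reduced words then correspond to minimal galleries starting at $A$.

\begin{lemma}\label{lem:gallery}
There is a set $\Omega\subset W$ of absorbing elements with the following
properties.
\begin{enumerate}
\item[(i)] $\Omega$ is connected under right multiplication by simple
reflections.
\item[(ii)] For each $i\in I$, some element of $\Omega$ has a reduced word
beginning with $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
First we show that Lemma \ref{lem:abs} also holds with $\epsilon=1$.
Let $\beta$ be as in that lemma, and suppose that the translation by $-\beta$
is absorbing.
Let $\beta'$ be the dominant element of $W_0(-\beta)$, and let $\alpha$ be the
unique positive root orthogonal to it.
Choose $v\in W_0$ such that $v\beta=-\beta'$ and $\alpha>0$ on $vA$.
On the four alcoves
$$A,\qquad vA+\beta',\qquad vA+2\beta',\qquad A+2\beta',$$
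the integer part of each positive root is non-decreasing.
So they lie in this order on a minimal gallery.
The middle pair is $W$-conjugate to $(A,A-\beta)$.
Hence the translation by $2\beta'$ is absorbing.
As $j$ varies, $\alpha$ runs over all the simple roots of $\g_0$, and our claim
follows.

Let $\mathcal C$ be the open dominant chamber.
If $\beta$ is dominant, $A'\subset\beta+\mathcal C$ is an alcove and
$v\in W_0$, then $A$, $vA$, $v(A+\beta)$, $vA'$ lie in this order on a minimal
gallery.
Consequently there is a number $n$ such that an alcove is absorbing as soon as
$|\alpha|>n$ on it for all positive roots $\alpha$ but at most one.

Since $\g_0$ has rank at least two, there is a path from $\mathcal C$ to
$-\mathcal C$ no point of which lies on two root hyperplanes.
Dilate it by a large factor, and let $\Omega$ be the set of alcoves whose
closures meet it.
These alcoves are absorbing and satisfy (i).
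The one at the beginning has a reduced word starting with $0$.
The one at the end has a reduced word starting with any given $i\in I_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:crystal}]
\emph{Step 1: the dimension.}
Fix a reduced word of an absorbing element.
Stratify $X_\mu$ by the values of $c$ which occur when the maps
\eqref{eq:bundle} are applied along this word.
The last variety reached is a point, so each stratum has dimension at most
$d(\mu)$.

For the opposite inequality, set $e(L)=\dim_LX_{\wt(L)}-d(\wt(L))$.
The base of \eqref{eq:bundle} is open in $X_{\mu-c\alpha_i}$.
Hence $e(L)\ge e(LJ_i)$.
Since $e$ vanishes on extremal lattices, $e\ge0$ everywhere.
Thus $X_\mu$ has pure dimension $d(\mu)$.

\medskip\noindent
\emph{Step 2: the crystal structure.}
Let $B$ be the set of irreducible components of all the $X_\mu$.
Define $\wt$, $\vphi_i$ and $\eps_i$ on $B$ by their generic values.
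By Step 1, each non-empty $X_\mu^{i,c}$ has pure dimension $d(\mu)$.
So the closures of its components are exactly the elements of $B$ with weight
$\mu$ and $\vphi_i=c$.

Take $b_0\in B$ with $\vphi_i(b_0)=0$.
The bundles \eqref{eq:bundle} over its open part give elements $b_c\in B$ for
$0\le c\le\eps_i(b_0)$.
These sequences partition $B$, and we declare them to be the $i$-strings:
$\tf_ib_c=b_{c-1}$.
This makes $B$ a semi-normal crystal.
If $L$ is general in $b$, then $LJ_i$ is general in $\tf_i^{\max}b$.
Applying $\tf^{\max}$ along a reduced word of an absorbing element therefore
always leads to a weight in $W_0\varpi_r$.
By Lemma \ref{lem:ext}, $B$ is connected.

\medskip\noindent
\emph{Step 3: the exchange rule.}
For non-adjacent $i,j$, the rule holds in $B$ because $\Ext^1(S_i,S_j)=0$.
Let $i,j$ be adjacent.
The modules with composition factors among $S_i,S_j$ are the modules over the
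preprojective algebra $\Pi'$ of type $A_2$.
The indecomposable ones are $S_i$, $S_j$ and the injective modules $U_i$, $U_j$
of length two, with tops $S_i$ and $S_j$ respectively.
Let
$$N=L/L_0\simeq U_i^{\oplus a}\oplus U_j^{\oplus a'}\oplus
S_i^{\oplus c}\oplus S_j^{\oplus c'}$$
be the largest quotient of $L$ which is a $\Pi'$-module.
Choose $L$ in a dense open subset of $b$ which meets no other component, and on
which the isomorphism class of $N$ is constant.

We claim that $cc'=0$.
Let $Q$ be the largest $\Pi'$-submodule of $V/L_0$.
For $l=i,j$ we have
$$\Ext^1(S_l,Q)\subset\Ext^1(S_l,V/L_0)=\Ext^2(S_l,L_0)=\Hom(L_0,S_l)^*=0.$$
So $Q$ is injective over $\Pi'$, and it contains an injective hull of $N$.
Suppose that $S_i\oplus S_j$ is a summand of $N$.
In the hull $U_j\oplus U_i$ of this summand, keep the line at the vertex $i$
fixed and move the line at the vertex $j$ out of the socle.
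This deforms $S_i\oplus S_j$ to a submodule isomorphic to $U_j$.
It thus deforms $L$ and changes the class of $N$, which contradicts the choice
of $L$.

The strings of $b$ along $(i,j,i)$ and $(j,i,j)$ are
$$(a+c,\ a+a'+c',\ a')\quad\text{and}\quad(a'+c',\ a+a'+c,\ a).$$
Since $cc'=0$, they are related by \eqref{eq:exchange}.

\medskip\noindent
\emph{Step 4: comparison with $B_r$.}
Let $w\in\Omega$.
Say that $b\in B$ and $b'\in B_r$ \emph{agree along} $w$ if they have the same
weight and the same string along a reduced word of $w$.
By the exchange rule, this does not depend on the reduced word.

It does not depend on $w\in\Omega$ either.
Indeed, suppose that $b$ and $b'$ agree along $w$.
If $ws_i<w$, they agree along $ws_i$, by truncating a reduced word of $w$ which
ends in $i$.
Let $ws_i>w$.
The elements reached from $b$ and $b'$ along $w$ have the same weight $\mu$,
and $\mu\in W_0\varpi_r$ by Step 2.
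Both have $\vphi_i=\max(0,\mu(i))$, so $b$ and $b'$ agree along $ws_i$.
Lemma \ref{lem:gallery}(i) now gives the independence of $w$.

Write $b\sim b'$ for this relation.
Using a reduced word which begins with $i$, as Lemma \ref{lem:gallery}(ii)
allows, we see that $b\sim b'$ implies $\vphi_i(b)=\vphi_i(b')$.
It also implies $\tf_ib\sim\tf_ib'$ and $\te_ib\sim\te_ib'$, unless both sides
vanish.
The two elements of weight $\varpi_r$ are related.
As both crystals are connected, each element of either one is related to an
element of the other.
That element is unique, since it is recovered from its string and from the only
element of the final weight $\mu\in W_0\varpi_r$.
Hence $\sim$ is the graph of an isomorphism $B\simeq B_r$.

Finally, the Frobenius map of $F$ permutes the components by a crystal
automorphism.
It fixes the element of weight $\varpi_r$, and therefore every element.
\end{proof}

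\section{The Hecke algebra}

We return to the finite field $F$.
Choose a curve $D$ for each $r\in I_0$, and let $\mathcal A$ be the algebra
generated by the resulting operators $H_r$.
It is commutative, by Proposition \ref{prop:comm}.
For $\kappa\in P_k$, set $H^\kappa=\prod_{r\in I_0}H_r^{\kappa(r)}$.

\begin{proof}[Proof of Theorem \ref{th:main}]
By \eqref{eq:Hr} and \eqref{eq:weight}, $H_r[\La']$ involves only weights
$\La\le\La'+\varpi_r$.
If $\La=\La'+\varpi_r$ is dominant, its coefficient is $1-t^{\La(r)}$, by Lemma
\ref{lem:ext}.
Hence
\begin{equation}\label{eq:tri}
H^\kappa[k\La_0]=\sum_{\nu\le\kappa}U_{\nu\kappa}[\nu],\qquad
U_{\kappa\kappa}=\prod_{r\in I_0}\prod_{a=1}^{\kappa(r)}(1-t^a)\ne0 .
\end{equation}
Thus $[k\La_0]$ is a cyclic vector for $\mathcal A$.
It follows that $T\mapsto T[k\La_0]$ is a bijection from $\mathcal A$ to
$\bigoplus\R[\La]$, and that $\mathcal A$ is its own centralizer.

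Two choices of the curves $D$ with no curve in common give algebras which
commute with each other, by Proposition \ref{prop:comm}.
These algebras are then equal.
Given any two choices, there is a third which has no curve in common with
either.
So $\mathcal A$ is independent of the choice.
For an arbitrary type $V$, we may choose the curves outside its support.
Then $H_V$ commutes with $\mathcal A$, so $H_V\in\mathcal A$.
Therefore $\cH_k(F)=\mathcal A$.
This proves (i), except for semisimplicity.

Let $\La\mapsto\La^*$ be the involution defined by duality of representations
of $\Gamma$, and set $\sigma[\La]=[\La^*]$.
The duality $L\mapsto L^\vee=\Ext^1_O(L,O)$ permutes the lattices in $V_D$
modulo $u^\Z$, after an identification of the dual type with $V_D$.
By \eqref{eq:res}, $\vphi(L^\vee)=\eps(L)^*$ and $\eps(L^\vee)=\vphi(L)^*$.
In \eqref{eq:Hr} we have $\La-\vphi(L)=\La'-\eps(L)$, and so
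$$\frac{H_r(\La,\La')}{(t)_\La}=\frac{H_r(\La'^*,\La^*)}{(t)_{\La'}}.$$
This says that $\sigma H_r\sigma$ is the adjoint of $H_r$ for the positive
definite form $\langle[\La],[\La']\rangle=\delta_{\La\La'}/(t)_\La$.

Some automorphism of $\Gamma$ takes each representation to its dual.
For a cyclic group it is the inversion.
For a binary dihedral group $\langle a,b\rangle$ of order $4m$, with $m$ odd
and $a$ of order $2m$, it is $a\mapsto a$, $b\mapsto ab$.
For the binary tetrahedral group it is an outer automorphism, and in the other
cases it is the identity.
Since $F^2$ is self-dual, this automorphism is the conjugation by an element of
$GL_2(F)$.
Transporting $V_D$ by that element, we see that $\sigma H_r\sigma$ is a
multiple of a Hecke operator.
So the commutative algebra $\cH_k(F)$ is stable under adjoints, and hence it is
semisimple.

Now we prove (ii).
Keep the same curves $D$ over all the fields $F_n$, so that $t=q^{-n}$.
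The summand in \eqref{eq:Hr} is $1+O(t)$ on the open subset
$$\{L\in X_{\La-\La'}\,;\,\vphi_i(L)\le\La(i)\text{ for all }i\in I\},$$
and it vanishes elsewhere.
By Theorem \ref{th:crystal}, this subset has pure dimension $d(\La-\La')$.
Its components are defined over $F$, and they correspond to the elements
counted in Lemma \ref{lem:KW}.
The Lang--Weil estimate now shows that, as $n\to\infty$, the operator $H_r$
tends to multiplication by $\chi_r$ in the fusion ring.

The triangular matrix $U$ in \eqref{eq:tri} therefore converges, and its
diagonal entries tend to $1$.
Hence $T_\la=\sum_\kappa(U^{-1})_{\kappa\la}H^\kappa$ tends to multiplication
by an element of the fusion ring.
This element is $[\la]$, because $T_\la[k\La_0]=[\la]$.
Finally,
$$\sum_\nu N_{\la\mu}^\nu(F_n)[\nu]=T_\la T_\mu[k\La_0]=T_\la[\mu]
\longrightarrow[\la]\cdot[\mu]=\sum_\nu N_{\la\mu}^\nu[\nu].\qedhere$$
\end{proof}

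\begin{example}
Let $\g$ be of type $D_n^{(1)}$ or $E_n^{(1)}$, and let $\varpi_r$ be the
highest root.
The non-zero weights of lattices are the roots $\alpha$ of $\g_0$.
By Lemma \ref{lem:ext},
$$H_r(\La,\La-\alpha)=\prod_{i\in I}\ \prod_{0\le a<\alpha(i)}(1-t^{\La(i)-a}).$$
By \eqref{eq:bundle}, $X_0$ is the union of the projective lines $X_0^{i,1}$
($i\in I$).
A point on the two lines $i$ and $j$ contains a lattice of weight
$-\alpha_i-\alpha_j$, with semisimple quotient.
Hence there is exactly one such point if $i$ and $j$ are adjacent, and there is
none otherwise.
The dual graph of $X_0$ is thus the affine Dynkin diagram.
If $n_i$ is the valency of the vertex $i$, then
$$H_r(\La,\La)=\sum_{i\in I}(1+t-n_it)(1-t^{\La(i)})
+t\sum_{\text{edges }\{i,j\}}(1-t^{\La(i)})(1-t^{\La(j)}).$$
At $t=0$ this is the number of $i$ with $\La(i)>0$.
In type $E_8^{(1)}$, these formulas give an explicit counterpart of the
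$q$-boson hopping operator, and \eqref{eq:Hr} supplies seven more operators
which commute with it.
\end{example}

\begin{problem}
Is $N_{\la\mu}^\nu(F)$ a rational function of $q$? Is it non-negative?
\end{problem}

\begin{problem}
Describe the joint spectrum of the $H_r$, and compare them with the
Hamiltonians of the affine $q$-Toda system of \cite{Et}.
\end{problem}

\begin{problem}
Which rings appear in the limit when $F$ does not split $\Gamma$, so that the
Frobenius map acts non-trivially on the McKay graph?
\end{problem}

\begin{thebibliography}{99}

\bibitem{AV} M. Artin and J.-L. Verdier,
\emph{Reflexive modules over rational double points},
Math. Ann. {\bf 270} (1985), 79--82.

\bibitem{BK} A. Braverman and D. Kazhdan,
\emph{Some examples of Hecke algebras for two-dimensional local fields},
Nagoya Math. J. {\bf 184} (2006), 57--84.

\bibitem{BIRS} A. B. Buan, O. Iyama, I. Reiten and J. Scott,
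\emph{Cluster structures for 2-Calabi--Yau categories and unipotent groups},
Compos. Math. {\bf 145} (2009), 1035--1079.

\bibitem{Et} P. Etingof,
\emph{Whittaker functions on quantum groups and $q$-deformed Toda operators},
Amer. Math. Soc. Transl. Ser. 2 {\bf 194} (1999), 9--25.

\bibitem{EFK} P. Etingof, E. Frenkel and D. Kazhdan,
\emph{Hecke operators and analytic Langlands correspondence for curves over
local fields}, Duke Math. J. {\bf 172} (2023), 2015--2071.

\bibitem{IR} O. Iyama and I. Reiten,
\emph{Fomin--Zelevinsky mutation and tilting modules over Calabi--Yau algebras},
Amer. J. Math. {\bf 130} (2008), 1087--1149.

\bibitem{Kac} V. G. Kac,
\emph{Infinite dimensional Lie algebras}, third edition,
Cambridge University Press, 1990.

\bibitem{KV} M. Kapranov and E. Vasserot,
\emph{Kleinian singularities, derived categories and Hall algebras},
Math. Ann. {\bf 316} (2000), 565--576.

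\bibitem{K1} M. Kashiwara,
\emph{Realizations of crystals}, Contemp. Math. {\bf 325} (2003), 133--139.

\bibitem{K2} M. Kashiwara,
\emph{On level-zero representations of quantized affine algebras},
Duke Math. J. {\bf 112} (2002), 117--175.

\bibitem{KS} M. Kashiwara and Y. Saito,
\emph{Geometric construction of crystal bases},
Duke Math. J. {\bf 89} (1997), 9--36.

\bibitem{Ko} C. Korff,
\emph{Cylindric versions of specialised Macdonald functions and a deformed
Verlinde algebra}, Comm. Math. Phys. {\bf 318} (2013), 173--246.

\bibitem{KoS} C. Korff and C. Stroppel,
\emph{The $\widehat{\mathfrak{sl}}(n)_k$-WZNW fusion ring: a combinatorial
construction and a realisation as quotient of quantum cohomology},
Adv. Math. {\bf 225} (2010), 200--268.

\bibitem{Lip} J. Lipman,
\emph{Rational singularities, with applications to algebraic surfaces and
unique factorization}, Publ. Math. IH\'ES {\bf 36} (1969), 195--279.

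\bibitem{Li1} P. Littelmann,
\emph{Paths and root operators in representation theory},
Ann. of Math. (2) {\bf 142} (1995), 499--525.

\bibitem{Li2} P. Littelmann,
\emph{Cones, crystals, and patterns},
Transform. Groups {\bf 3} (1998), 145--179.

\bibitem{Lu} G. Lusztig,
\emph{Quivers, perverse sheaves, and quantized enveloping algebras},
J. Amer. Math. Soc. {\bf 4} (1991), 365--421.

\bibitem{Mi} Y. Mizuno,
\emph{Rotation fixed points of undecorated braid varieties and fusion rings of
affine Lie algebras}, arXiv:2610.02034.

\bibitem{NS} S. Naito and D. Sagaki,
\emph{Crystal of Lakshmibai--Seshadri paths associated to an integral weight of
level zero for an affine Lie algebra},
Int. Math. Res. Not. (2005), no. 14, 815--840.

\bibitem{Na} H. Nakajima,
\emph{Instantons on ALE spaces, quiver varieties, and Kac--Moody algebras},
Duke Math. J. {\bf 76} (1994), 365--416.

\bibitem{RV} I. Reiten and M. Van den Bergh,
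\emph{Two-dimensional tame and maximal orders of finite representation type},
Mem. Amer. Math. Soc. {\bf 80} (1989), no. 408.

\bibitem{Sa} Y. Saito,
\emph{Crystal bases and quiver varieties},
Math. Ann. {\bf 324} (2002), 675--688.

\bibitem{VdB} M. Van den Bergh,
\emph{Three-dimensional flops and noncommutative rings},
Duke Math. J. {\bf 122} (2004), 423--455.

\bibitem{Wa} M. A. Walton,
\emph{Fusion rules in Wess--Zumino--Witten models},
Nuclear Phys. B {\bf 340} (1990), 777--790.

\end{thebibliography}
\end{document}
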